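\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper]{geometry}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\rmi}{{\rm i}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Threshold expansions for $N$-body operators]{Resolvent expansions at all thresholds of $N$-body Schr\"odinger operators and their applications}
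\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the cut-off resolvent of an $N$-body Schr\"odinger operator has a complete asymptotic expansion into powers and logarithms at every threshold. The numbers of particles and of clusters are arbitrary, and the threshold may be embedded in the continuous spectrum. The particles move in dimension at least three, the potentials decay rapidly and are analytic outside a compact set, and no proper subsystem is singular at one of its own thresholds. The Efimov effect shows that the last condition cannot be dropped, and we prove that it holds for almost all coupling constants. It follows that eigenvalues do not accumulate and that, for almost all coupling constants, the time evolution at bounded energy has a complete local expansion. We also show that, unlike for two particles with an interaction of finite range, the threshold series can diverge.
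\end{abstract}

\maketitle

\section{Introduction}

Near an energy $\tau$ at which a new branch of continuous spectrum begins, the resolvent of a Schr\"odinger operator $H$, localized by a cut-off function $\chi$, is expected to behave like
\begin{equation}\label{intro}
\chi(H-\lambda)^{-1}\chi\sim\sum_j k^jA_j(\log k),\qquad k=(\tau-\lambda)^{1/2}\to0 .
\end{equation}
Such expansions determine the decay of solutions for large times, and they prevent eigenvalues from accumulating at $\tau$. For two particles they are classical (\cite{JK,Mu,JN}, and \cite{GH} for conic ends). M\"uller and Strohmaier \cite{MS} developed a function theory for convergent series of this type, the Hahn meromorphic functions. Their Fredholm theorem shows that \eqref{intro} converges for compactly supported perturbations of Euclidean space; see also \cite{CD}. These arguments start from an explicit model at infinity, of which $H$ is a relatively compact perturbation.

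For three or more particles there is no such model, since the potentials do not decay along the collision planes. Every eigenvalue of a subsystem produces a threshold. Away from the thresholds the resolvent is well understood, by Mourre theory \cite{PSS} and by complex deformation \cite{BC,Ge}. The stationary approach to asymptotic completeness \cite{Fa,Ha,Si} gives bounds up to the thresholds under hypotheses similar to ours. Expansions are known at thresholds where the system breaks up into \emph{two} clusters, so that an effective two-body problem remains. This is the work of Derezi\'nski \cite{De} and Wang \cite{Wa} and the subject of the monograph of Skibsted and Wang \cite{SW}. At thresholds with three or more clusters the leading terms have been predicted in physics (see e.g.\ \cite{AR}), but to our knowledge no complete expansion has been proved for short-range interactions.

In this paper we prove \eqref{intro} for any number of particles and at any threshold. The particles move in $\R^\nu$, $\nu\ge3$. The admissible potentials include all bounded potentials of compact support, as well as Yukawa and Gaussian potentials, with no restriction on size or sign. The only spectral assumption is that the proper subsystems having $\tau$ as a threshold are regular there, which means that their cut-off resolvents stay bounded. Without it the statement is false, because of the Efimov effect \cite{Ya}. We show that the assumption holds, at all thresholds simultaneously, for almost all values of the pair coupling constants.

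The $A_j$ are rational functions. If $H$ itself is regular at $\tau$ they are polynomials, and the first singular term at a threshold with $m$ clusters has order at least $\nu(m-1)-2$. This is the order suggested by Wigner's threshold law \cite{Wi}. Such a threshold then contributes $O(t^{-\nu(m-1)/2})$ to the local time evolution, and we obtain all further terms. The right hand side of \eqref{intro} is a Hahn series, so it is natural to ask whether it converges as in \cite{MS}. We show that in general it does not: it diverges for four particles in $\R^3$, three of which interact through a three-body potential.

The proof replaces the missing model by an autonomous differential equation. After a complex deformation we remove the slow motion of the clusters by an infrared regulator, and we follow the rescaled effective interaction of the clusters as the regulator is switched off. This is the flow equation of Wilson and Polchinski \cite{Po}. Renormalization flows were brought into spectral theory by Bach, Fr\"ohlich and Sigal \cite{BFS}, and they are used formally in few-body physics \cite{BMR}. Here the flow is a contraction near zero, and its linear part acts diagonally on Taylor polynomials. This produces the powers and logarithms. To enter the region of contraction we argue by induction over subsystems. At each step we add a counterterm of finite rank, and afterwards we remove it by a finite-dimensional inversion as in \cite{MS}.

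Section \ref{sec:setting} fixes the class of operators and of expansions. Sections \ref{sec:cluster} and \ref{sec:deform} contain the facts on cluster decompositions and complex deformation that we need. The flow is analyzed in section \ref{sec:flow}. The main result is Theorem \ref{main} in section \ref{sec:main}. Section \ref{sec:appl} treats generic coupling constants (Theorem \ref{generic}), eigenvalues and time decay (Theorem \ref{decay}), and divergence (Theorem \ref{diverge}).

\section{Many-body operators and threshold expansions}\label{sec:setting}

Let $X$ be a Euclidean space and let $\{X^a\}_{a\in\cA}$ be a finite family of distinct subspaces which is closed under sums and contains $X^0=\{0\}$ and $X^\top=X$. We write $a\le b$ if $X^a\subset X^b$, and
\[
X^{a\vee b}=X^a+X^b,\qquad X_a=(X^a)^\perp,\qquad X_a^b=X_a\cap X^b .
\]
The components of $x$ in $X^a$ and $X_a$ are $x^a$ and $x_a$. For $a\ne0$ let $V_a$ be a real measurable function on $X^a$. The following is assumed throughout.
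\begin{enumerate}
\item[(A1)] $\dim X_a^b\ge3$ whenever $a<b$.
\item[(A2)] $|V_a(y)|\le C/|y|$. For some $r_0,\delta_0>0$ the function $V_a$ extends holomorphically to $\{|\Re y|>r_0,\ |\Im y|<\delta_0|\Re y|\}$, and it is $O(|y|^{-n})$ there for every $n$.
\end{enumerate}
With $p=-\rmi\nabla$, the subsystem $b$ is the self-adjoint operator
\[
H^b=p^2+\sum_{0<a\le b}V_a(x^a)\quad\text{on }L^2(X^b),
\]
whose domain is the Sobolev space of order two. We put $H^0=0$ on $\C$, $H=H^\top$ and $R^b(\lambda)=(H^b-\lambda)^{-1}$. The set $\cT^b$ of \emph{thresholds} of $H^b$ consists of all eigenvalues of all $H^a$ with $a<b$.

\begin{example}
For $N$ particles in $\R^\nu$ with arbitrary masses, $X$ is the center of mass frame with the mass metric, and $\cA$ is the set of partitions of $\{1,\dots,N\}$. If $a$ has $m$ clusters then $\dim X_a=\nu(m-1)$. Thus {\rm(A1)} holds for $\nu\ge3$.
\end{example}

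\begin{definition}
The operator $H^b$ is \emph{regular at} $\tau\in\R$ if $\chi R^b(\tau+\rmi\eta)\chi$ stays bounded as $\eta\downarrow0$, for every bounded function $\chi$ of compact support. We say that $H$ satisfies $(\mathrm R_\tau)$ if $H^b$ is regular at $\tau$ for all $b<\top$ with $\tau\in\cT^b$.
\end{definition}

For two particles, regularity at $0$ is the absence of a zero eigenvalue and of a zero resonance.

\begin{example}\label{repulsive}
If all $V_a\ge0$, then all $H^b$ with $b\ne0$ are regular at $0$. Indeed, $\|\chi R^b(\rmi\eta)\chi\|\le\sqrt2\,\|\chi(H^b+\eta)^{-1}\chi\|\le\sqrt2\,\|\chi p^{-2}\chi\|$ for real $\chi$, and this is finite by Hardy's inequality.
\end{example}

By a rational function with values in a Banach space we mean a polynomial with values in that space divided by a scalar polynomial.

\begin{definition}
Let $F$ be a holomorphic function of $k$, defined for small $k$ in a sector. It has a \emph{complete expansion} if there are $j_0\in\Z$ and rational functions $A_j$ such that for every $n$
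\[
F(k)=\sum_{j_0\le j<n}k^jA_j(\log k)+O(|k|^{n-1/2}).
\]
Let $d\ge3$. The expansion is \emph{of type $d$} if $j_0=0$, all $A_j$ are polynomials, and
\begin{itemize}
\item for $j<d-2$ the polynomial $A_j$ is const, and it vanishes if $j$ is odd;
\item $A_{d-2}$ is constant if $d$ is odd, and has degree at most one if $d$ is even.
\end{itemize}
\end{definition}

Expanding each $A_j$ at infinity turns a complete expansion into a Hahn series for the group $\Z\times\Z$ in the sense of \cite{MS}. No convergence is required. Both notions are unchanged if $k$ is multiplied by a constant.

\begin{lemma}\label{ring}
Both classes are closed under sums and products. If a scalar function $F$ has a non-zero complete expansion, then $1/F$ has a complete expansion. If an operator valued function $F$ has an expansion of type $d$ with $A_0$ invertible, then so does $F^{-1}$.
\end{lemma}
\begin{proof}
The first statement is immediate. For the others factor out the first non-zero term. The remaining factor is $1+O(|k|^{1/2})$ and is inverted by the geometric series.
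\end{proof}

\section{Operators with a cluster decomposition}\label{sec:cluster}

We use a smooth version of the graded algebras of \cite{ABG}. Everything in this section applies equally with $X^b$ in place of $X$. Let $1_y$ be the characteristic function of the unit ball centered at $y$.

\begin{definition}
The space $\cC_a$ consists of the bounded operators $T$ on $L^2(X)$ which commute with the translations in $X_a$ and satisfy, for all $n$,
\[
\|1_yT1_{y'}\|\le C_n(1+|y-y'|+|y^a|)^{-n}.
\]
We put $\cC=\sum_a\cC_a$. For $T=\sum_cT_c$ with $T_c\in\cC_c$ we write $T_{[a]}=\sum_{c\le a}T_c$.
\end{definition}

Since $|y^{a\vee b}|\le C(|y^a|+|y^b|)$, we have $\cC_a\cC_b\subset\cC_{a\vee b}$. Choose $e\in X_a$ with $e^c\ne0$ for all $c\not\le a$. As $t\to\infty$, the translates of $T$ and $T^*$ by $te$ converge strongly to $T_{[a]}$ and $T_{[a]}^*$. Hence the components $T_c$ are unique, the map $T\mapsto T_{[a]}$ is a homomorphism, and $\|T_{[a]}^{-1}\|\le\|T^{-1}\|$ if $T$ is invertible.

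\begin{lemma}\label{inverse}
Let $T\in\cC$.
\begin{enumerate}[a)]
\item If $T$ is invertible on $L^2(X)$, then $T^{-1}\in\cC$. Inversion preserves smooth dependence on parameters.
\item If $T_{[a]}$ is invertible for all $a<\top$, then there is $Q\in\cC$ with $QT-1,\ TQ-1\in\cC_\top$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $T_{[a]}^{-1}\in\sum_{c\le a}\cC_c$ for all $a<b$. Since $(T_{[a]}^{-1})_{[c]}=T_{[c]}^{-1}$, the component $Q_c$ of $T_{[a]}^{-1}$ does not depend on $a\ge c$. Put $Q=\sum_{c<b}Q_c$. Then $K=T_{[b]}Q-1$ satisfies $K_{[a]}=0$ for all $a<b$, so $K\in\cC_b$. The same holds for $QT_{[b]}-1$.

Suppose that $T_{[b]}$ is invertible too. Rapid decay of $\|1_yS1_{y'}\|$ in $y-y'$ is equivalent to the boundedness of all iterated commutators of $S$ with $x$. This property passes from $T_{[b]}$ to its inverse. Therefore $T_{[b]}^{-1}-Q=-T_{[b]}^{-1}K\in\cC_b$.

Induction over $b$ gives b) and the first part of a). The argument bounds the seminorms of $T^{-1}$ in terms of those of $T$ and of $\|T^{-1}\|$. Smooth dependence thus follows from the resolvent identity.
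\end{proof}

\section{Complex deformation}\label{sec:deform}

We deform $H$ along a vector field of the type introduced by Graf \cite{Gr}, following G\'erard \cite{Ge}. Fix $r>2r_0$, and let $B$ denote the ball of radius $r$ about the origin of $X^b$.

\begin{lemma}
There are $u_a\in C_c^\infty(X^a;X^a)$ such that the vector fields $v^b(x)=x+\sum_{a\le b}u_a(x^a)$ on $X^b$ satisfy $(v^b(x))^c=0$ whenever $c\le b$ and $|x^c|\le r$.
\end{lemma}
\begin{proof}
Suppose that the $u_a$ with $a<b$ have been found, and put $\tilde v(x)=x+\sum_{a<b}u_a(x^a)$. Given $x\in X^b$, let $a'$ be the join of all $a<b$ with $x^a\in\supp u_a$ or $|x^a|\le r$. If $|x|$ is large, then $a'<b$ and $\tilde v(x)=x_{a'}+v^{a'}(x^{a'})$. So $\tilde v$ has the required property outside some ball. Take $u_b=-\psi\tilde v$, where $\psi\in C_c^\infty$ equals $1$ on that ball.
\end{proof}

For small real $\theta$ we conjugate $H^b$ by the unitary map $f\mapsto\det(1+\theta Dv^b)^{1/2}f(x+\theta v^b(x))$ and call the result $H^b(\theta)$. The potential $V_a$ is unchanged where $|x^a|\le r$. By (A2) the coefficients of $H^b(\theta)$ therefore extend holomorphically to small complex $\theta$. We fix a small $\theta\in\rmi\R_+$ and put $\varphi=2\arg(1+\theta)>0$. For given $\tau\in\R$ let
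\[
L^b=(1+\theta)^2(H^b(\theta)-\tau),\qquad z=(1+\theta)^2(\lambda-\tau).
\]
The half plane $\Im\lambda>0$ corresponds to $\varphi<\arg z<\pi+\varphi$.

Apart from the terms $1_{\{|x^a|\le r\}}V_a(x^a)$, all coefficients of $L^b$ belong to $\cC$. To see this, note that a coefficient of the kinetic part is a function of the jets of the $u_c(x^c)$. By inclusion and exclusion it is a sum over subsets $S\subset\cA$ of terms which depend only on the jets with $c\in S$, and which vanish when one of these jets does. Such a term lies in $\cC_{\bigvee S}$. The same argument applies to the deformed tail of $V_a$, and gives terms in $\cC_{a\vee\bigvee S}$. Using Hardy's inequality for the singular terms we obtain
\begin{equation}\label{large}
(L^b-p^2)(p^2+M)^{-1}\in\cC,\qquad \|(L^b-p^2)(p^2+M)^{-1}\|\le\tfrac12\quad\text{for large }M .
\end{equation}
By Lemma \ref{inverse} it follows that $(L^b+M)^{-1}\in(p^2+M)^{-1}\cC$.

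For $T=L^b+S$ with $S\in\cC$ we have $T_{[a]}=L^a+p_a^2+S_{[a]}$. This is a direct integral over the momenta in $X^b_a$. By \eqref{large} and continuity it is invertible as soon as all its fibers are.

We call $u$ \emph{rapidly decreasing} if $\langle x\rangle^nu\in L^2$ for all $n$. Let $\cD$ be the space of functions which are rapidly decreasing together with their derivatives up to order two.

\begin{lemma}\label{fredholm}
Let $T=L^b+S$ with $S\in\cC$. If $T$ is invertible, then $T^{-1}\in\cC$. If $T_{[a]}$ is invertible for all $a<b$, then $T$ is Fredholm, and the kernels of $T$ and $T^*$ lie in $\cD$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{inverse} to $T(L^b+M)^{-1}=1+F$, where $F=(S-M)(L^b+M)^{-1}$. This gives the first claim. For the second let $Q(1+F)=1+K$ and $(1+F)Q=1+K'$ with $K,K'\in\cC_b$. Then
\[
(1-QF)(1+F)=1-KF,\qquad(1+F)(1-FQ)=1-FK'.
\]
The operators $KF$ and $FK'$ are compact, because $\langle x\rangle^{-1}(p^2+M)^{-1}$ is. If $Tu=0$, then $f=(L^b+M)u$ satisfies $f=-Kf$. So $f$ is rapidly decreasing and $u\in\cD$. The adjoint has the same form as $T$.
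\end{proof}

We use Calder\'on's uniqueness theorem in the following form \cite[Theorem 17.2.1]{Ho}. Consider a second order elliptic operator on a connected open set, with smooth principal symbol $\sigma$ and locally bounded lower order coefficients. Assume that $t\mapsto\sigma(x,\xi+t\xi')$ has simple roots whenever $\xi,\xi'$ are real and linearly independent. Then a solution which vanishes on a non-empty open set vanishes identically. As $\theta$ is small, this applies to $H^b-\lambda$, $L^b-z$ and their adjoints on the complement of the planes $\{x^a=0\}$. That complement is connected by (A1).

\begin{lemma}\label{ucp}
Let $Z:L^2_{\rm comp}\to L^2_{\rm loc}$ be continuous, and suppose that $(L^b-z)Z=0$ and $(L^b-z)^*Z^*=0$ away from these planes. If $1_OZ1_O=0$ for a non-empty bounded open set $O$, then $Z=0$.
\end{lemma}
\begin{proof}
Unique continuation gives $Z1_O=0$. Thus $1_OZ^*=0$, and unique continuation for the adjoint gives $Z^*=0$.
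\end{proof}

\begin{proposition}\label{physical}
\begin{enumerate}[a)]
\item For $\Im\lambda>0$ the operator $L^b-z$ is invertible, and
\[
1_BR^b(\lambda)1_B=(1+\theta)^2\,1_B(L^b-z)^{-1}1_B .
\]
\item If $\tau\notin\cT^b$, then $(L^b-z)^{-1}$ is meromorphic near $z=0$. It has a pole there if and only if $\tau$ is an eigenvalue of $H^b$. The pole is simple, the Riesz projection $P_b$ has finite rank, and the ranges of $P_b$ and $P_b^*$ lie in $\cD$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use induction over $b$, the case $b=0$ being trivial.

a) The fibers $L^a+\xi^2-z$ of $(L^b-z)_{[a]}$ are invertible, so $L^b-z$ is Fredholm. Let $\lambda$ be near $-M+\rmi$ with $M$ large. Then $1_B(H^b(\theta')-\lambda)^{-1}1_B$ is holomorphic for $|\theta'|\le|\theta|$. It is constant for real $\theta'$, since $v^b=0$ on $B$. Hence $(L^b-z)^{-1}$ is meromorphic for $\Im\lambda>0$, and the identity holds. The leading coefficient $Z$ at a pole would satisfy $1_BZ1_B=0$, which contradicts Lemma \ref{ucp}.

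b) For $a<b$ the operator $L^a$ is invertible by induction, and $L^a+\xi^2$ is invertible for $\xi\ne0$ by a). So $L^b$ is Fredholm, and the resolvent is meromorphic near $0$. As $\lambda=\tau+\rmi\eta\to\tau$, the operator $(\tau-\lambda)R^b(\lambda)$ converges strongly to the eigenprojection $\Pi$ of $H^b$ at $\tau$. By Lemma \ref{ucp} and a), a pole must therefore be simple, and it forces $\Pi\ne0$. Conversely, if $\Pi\ne0$ then $1_B\Pi1_B\ne0$ by unique continuation, so there is a pole. The rest follows from Lemma \ref{fredholm}.
\end{proof}

\section{A renormalization flow}\label{sec:flow}

In this section we fix $b\in\cA$ and a non-empty set $I$ of elements $\alpha<b$, called channels. Each channel carries a finite-dimensional Hilbert space $\fh_\alpha$. We add one further index $\sigma$, the source, with $X_\sigma=X_b$ and an arbitrary Hilbert space $\fh_\sigma$. We also fix $0<\kappa\le1/4$ and put
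\[
d=\min_{\alpha\in I}\dim X_\alpha^b\ge3 .
\]

\begin{definition}
A \emph{kernel on the scale} $\Lambda$ is a family $W$ of continuous functions $W_a^{\alpha\beta}(p,p',z)$ with values in $\mathcal B(\fh_\beta,\fh_\alpha)$, defined for
\[
p\in X_\alpha,\quad p'\in X_\beta,\quad p_a=p'_a,\quad|p|,|p'|\le\Lambda,\quad|z|\le\kappa\Lambda^2 .
\]
Here $\alpha,\beta\in I\cup\{\sigma\}$. The \emph{level} $a$ satisfies $\alpha,\beta<a\le b$ if $\alpha,\beta\in I$, and $a=b$ otherwise. For $\Lambda=1$ we denote by $\|W\|_n$ the maximum of the $C^n$ norms of these functions, where $z$ counts as two real variables.
\end{definition}

The total momentum $\xi=p_b\in X_b$ and the energy $z$ are parameters. For fixed $(\xi,z)$ a kernel defines the bounded operator
\[
(Wf)_\alpha(p)=\sum_{\beta,a}\int_{X_\beta^a}W_a^{\alpha\beta}(p,p_a+q,z)f_\beta(p_a+q)\,dq
\]
on the direct sum of the spaces $L^2(\{p\in\xi+X^b_\alpha:|p|\le\Lambda\};\fh_\alpha)$. These operators determine $W$, because different levels give mutually singular measures. The four blocks of $W$ are denoted by $W^{II}$, $W^{I\sigma}$, $W^{\sigma I}$ and $W^{\sigma\sigma}$. A scalar function $C(p,z)$ acts by multiplication on the channels and by zero on the source.

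\begin{lemma}\label{product}
Let $C(p,z)$ be smooth and zero for $|p|\ge1$. If $W$ and $\tilde W$ are kernels on the scale $1$, then so is $WC\tilde W$, and
\[
\|WC\tilde W\|_n\le C_n\sum_{i+j\le n}\|W\|_i\|\tilde W\|_j .
\]
\end{lemma}
\begin{proof}
Consider $W_a^{\alpha\beta}C\tilde W_c^{\beta\gamma}$. The projection $q\mapsto q_c$ maps $X_\beta^a$ onto $X_c^{a\vee c}$, with kernel $X_\beta^a\cap X^c$. By a linear change of variables the product is therefore of level $a\vee c$, and it equals a constant times
\[
\int_{X_\beta^a\cap X^c}W_a^{\alpha\beta}(p,\ell+y,z)\,C(\ell+y,z)\,\tilde W_c^{\beta\gamma}(\ell+y,p',z)\,dy .
\]
Here $\ell\in X_\beta$ is a linear function of $(p,p')$ with $\ell_a=p_a$ and $\ell_c=p'_c$. Since $C$ vanishes to infinite order on the unit sphere, we may differentiate under the integral sign.
\end{proof}

Put $e(\alpha,a)=\frac12\dim X_\alpha^a-1$ for $\alpha\in I$, and $e(\sigma,b)=0$. For a kernel on a scale $\Lambda\ge t$ we define a kernel on the scale $1$ by
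\[
(D_tW)_a^{\alpha\beta}(p,p',z)=t^{e(\alpha,a)+e(\beta,a)}\,W_a^{\alpha\beta}(tp,tp',t^2z).
\]
In terms of operators, $D_t$ compresses to $|p|\le t$, conjugates by the unitary dilation, and multiplies by $t^{-1}$ for each channel index. Hence, if $C$ vanishes for $|p|\ge t$,
\begin{equation}\label{covariance}
D_t(WC\tilde W)=(D_tW)\;t^2C(tp,t^2z)\;(D_t\tilde W).
\end{equation}
By (A1) we have $e(\alpha,a)\ge\frac12$. So for $t\le1$ the norm of $D_t$ with respect to $\|\cdot\|_n$ is at most $t$ on the block $II$, at most $t^{d/2-1}$ on the mixed blocks, and at most $1$ on the block $\sigma\sigma$.

For bounded operators $W$ and $C$ we write $W\star C=W(1-CW)^{-1}$, and we say that it is defined if the inverse exists. If $W\star C$ is defined, then $1-(C+C')W=(1-C'(W\star C))(1-CW)$. Therefore
\begin{equation}\label{group}
W\star(C+C')=(W\star C)\star C',
\end{equation}
and either side is defined if the other is.

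Fix a smooth radial function $m\ge0$ with $m(p)=1$ for $p^2\le\frac12$ and $m(p)=0$ for $|p|\ge1$. Put
\[
m_t(p)=t^2m(p/t),\quad m_0=0,\qquad G_t=(p^2-z+m_t(p))^{-1},\qquad C_t=G_t-G_1 .
\]
For $t>0$ the function $G_t$ is smooth for $|z|\le\kappa t^2$, and $G_0$ is smooth for $z\notin[0,\infty)$. For $t\le s$ the difference $G_t-G_s$ vanishes for $|p|\ge s$.

\begin{theorem}\label{flow}
There is $\varepsilon>0$ such that the following holds for every smooth kernel $W$ on the scale $1$ with $\|W^{II}\|_0\le\varepsilon$.
\begin{enumerate}[a)]
\item For $0<t\le1$, $|\xi|\le t$ and $|z|\le\kappa t^2$ the operator $W\star C_t$ is defined, and $W(t)=D_t(W\star C_t)$ is a smooth kernel. In every norm $\|\cdot\|_n$,
\[
W^{II}(t)=O(t),\qquad W^{I\sigma}(t),\ W^{\sigma I}(t)=O(t^{d/2-1}),
\]
and $W^{\sigma\sigma}(t)$ tends to a constant $\Theta_0\in\mathcal B(\fh_\sigma)$ as $t\to0$.
\item Let $\delta>0$. For $\xi=0$ and small $z$ with $\delta\le\arg z\le2\pi-\delta$ the operator $W\star C_0$ is defined. If its block $\Theta(z)=(W\star C_0)^{\sigma\sigma}$ is holomorphic, then it has an expansion of type $d$ in $(-z)^{1/2}$, with constant term $\Theta_0$.
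\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Existence.} Let $\varepsilon$ be small. If $\|W^{II}\|_0\le2\varepsilon$ and $\frac12\le t\le1$, then the series $W\star C_t=W+WC_tW+\cdots$ converges uniformly by Lemma \ref{product}, because only $W^{II}$ occurs as an inner factor. By \eqref{covariance} and \eqref{group} we have $W(st)=D_t(W(s)\star C_t)$ whenever the right hand side is defined. So $W(t)$ exists as long as $\|W^{II}(t)\|_0\le2\varepsilon$. Since $\partial_t(W\star C_t)=(W\star C_t)(\partial_tG_t)(W\star C_t)$, it satisfies
\begin{equation}\label{duhamel}
W(t)=D_tW+\int_t^1D_{t/s}N(s)\,\frac{ds}s,\qquad N(s)=W(s)\,\dot C\,W(s).
\end{equation}
Here $\dot C=G_1^2\,(2m-p\cdot\nabla m)$ is smooth and vanishes for $|p|\ge1$. For $x_n(t)=t^{-1}\|W^{II}(t)\|_n$ we obtain
\begin{equation}\label{gronwall}
x_n(t)\le x_n(1)+C_n\sum_{i+j\le n}\int_t^1x_i(s)x_j(s)\,ds .
\end{equation}
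For small $\varepsilon$ this gives $x_0(t)\le2\varepsilon$, so $W(t)$ exists for all $t\in(0,1]$.

For $n\ge1$ the inequality \eqref{gronwall} is linear in $x_n$. By induction and Gronwall's lemma it bounds $x_n$ on $(0,1]$. The same argument bounds $t^{1-d/2}$ times the norms of the mixed blocks. Thus $N^{\sigma\sigma}(s)=O(s^{d-2})$, and $W^{\sigma\sigma}(t)$ is bounded. Equation \eqref{duhamel} is locally solvable in $C^n$, and its solution is unique in $C^0$. These a priori bounds therefore show that $W(t)$ is smooth and satisfies the estimates in a).

\emph{Expansion in $t$.} By a \emph{power sum} we mean a finite sum of terms $t^\omega(\log t)^lK$. Here $\omega\in\frac12\N_0$, and $K$ is a smooth kernel whose entry $K^{\alpha\beta}$ vanishes unless
\begin{equation}\label{parity}
\omega\in\tfrac12(\dim X_\alpha+\dim X_\beta)+\Z .
\end{equation}
The product in Lemma \ref{product} preserves power sums. We claim that for every $\mu\in-\frac14+\frac12\N_0$ the kernel $W(t)$ is a power sum with exponents less than $\mu$, plus a remainder which is $O(t^\mu)$ in all norms.

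This is clear for $\mu=-\frac14$. Suppose it holds for $\mu$, and let $\mu'=\mu+\frac12$. The blocks which enter $N(s)$ are all $O(s^{1/2})$. Hence $N(s)$ is a power sum with exponents less than $\mu'$, plus $O(s^{\mu'})$. Taylor's formula at the origin splits any smooth kernel as $K=\sum_{\omega<\mu'}\Pi_\omega K+K^\perp$, where $\Pi_\omega K$ is a polynomial kernel satisfying \eqref{parity}, and
\[
D_s\Pi_\omega K=s^\omega\Pi_\omega K,\qquad\|D_sK^\perp\|_n\le Cs^{\mu'+1/4}\|K\|_{n'}
\]
for some $n'$ depending on $n$ and $\mu'$. This takes care of $D_tW$. The integral in \eqref{duhamel} equals
\begin{equation}\label{split}
\sum_{\omega<\mu'}t^\omega\int_t^1s^{-\omega}\,\Pi_\omega N(s)\,\frac{ds}s+\int_t^1D_s\big(N(t/s)^\perp\big)\,\frac{ds}s .
\end{equation}
In the first integrals the power sum is integrated explicitly. For the remainder we write $\int_t^1=\int_0^1-\int_0^t$, which gives a multiple of $t^\omega$ and an error $O(t^{\mu'})$. In the last integral the remainder contributes $O(t^{\mu'})$. For the power sum we extend that integral to $(0,1)$, with an error $O(t^{\mu'+1/4})$, and obtain a power sum. This proves the claim.

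In the block $\sigma\sigma$ all exponents are integers, by \eqref{parity}. Since $N^{\sigma\sigma}(s)=O(s^{d-2})$, formula \eqref{split} also shows the following. For $j<d-2$ the term of order $j$ in $W^{\sigma\sigma}(t)$ is $t^j$ times a polynomial in the range of $\Pi_j$. At order $d-2$ there is at most a first power of $\log t$, and its coefficient lies in the range of $\Pi_{d-2}$. The case $j=0$ completes the proof of a).

\emph{Proof of b).} Let $\xi=0$ and $z=t^2\zeta$ with $\kappa/2\le|\zeta|\le\kappa$. The function $C_0(p,\zeta)$ is bounded uniformly in the sector. By \eqref{group} and a), the operator $W\star C_0$ is therefore defined for small $t$, and
\[
\Theta(t^2\zeta)=W^{\sigma\sigma}(t)+W^{\sigma I}(t)\,C_0\big(1-W^{II}(t)C_0\big)^{-1}W^{I\sigma}(t),
\]
where the right hand side is evaluated at $\zeta$. The geometric series gives an expansion $\Theta(t^2\zeta)\sim\sum_{j\in\N_0}t^jF_j(\log t,\zeta)$, uniformly in $\zeta$, with $F_j$ polynomial in the first variable.

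The coefficients of such an expansion are unique and are obtained as uniform limits. Hence $t^jF_j(\log t,\zeta)$ is holomorphic in $\zeta$ and depends only on $z=t^2\zeta$. As a holomorphic function of $z$ it is annihilated by a power of $z\partial_z-j/2$. So it is $(-z)^{j/2}$ times a polynomial in $\log(-z)$.

Finally, the second summand above is $O(t^{d-2})$. At $\xi=0$ an element of the range of $\Pi_j$ in the block $\sigma\sigma$ is a homogeneous polynomial of degree $j/2$ in $(\zeta,\bar\zeta)$, so it vanishes for odd $j$. Thus the expansion is of type $d$.
\end{proof}

\section{The resolvent at a threshold}\label{sec:main}

For a threshold $\tau$ of $H$, let $\mathcal I$ be the set of minimal elements among those $\alpha\in\cA$ for which $\tau$ is an eigenvalue of $H^\alpha$. Put $d(\tau)=\min_{\alpha\in\mathcal I}\dim X_\alpha$. For particles in $\R^\nu$ this is $\nu(m-1)$, where $m$ is the least number of clusters in a channel opening at $\tau$.

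\begin{theorem}\label{main}
Let $\tau$ be a threshold of $H$, assume $(\mathrm R_\tau)$, and let $\chi$ be bounded with compact support. Then for some $\delta>0$ the function $\chi(H-\lambda)^{-1}\chi$ extends holomorphically from the upper half plane to
\[
0<|\lambda-\tau|<\delta,\qquad-\delta<\arg(\lambda-\tau)<\tfrac32\pi .
\]
There it has a complete expansion in operator norm,
\[
\chi(H-\lambda)^{-1}\chi\sim\sum_{j=-2}^\infty k^jA_j(\log k),\qquad k=(\tau-\lambda)^{1/2},
\]
and the values of $A_{-2}$ and $A_{-1}$ have finite rank. If $H$ is regular at $\tau$, then the expansion is of type $d(\tau)$.
\end{theorem}

\begin{proof}
Choose $r$ in section \ref{sec:deform} so large that $\supp\chi\subset B$, and fix $\kappa<\min(\frac14,\sin\varphi)$.

\emph{Step 1: the regulator.} For $\alpha\in\mathcal I$ we have $\tau\notin\cT^\alpha$. Let $P_\alpha$ be the projection from Proposition \ref{physical} and let $\fh_\alpha$ be its range. Given $b$, let $I=\{\alpha\in\mathcal I:\alpha\le b\}$. Let
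\[
J:\bigoplus_{\alpha\in I}L^2(X_\alpha^b;\fh_\alpha)\to L^2(X^b)
\]
be the sum of the inclusions, and let $J'=(P_\alpha\otimes1)_{\alpha\in I}$ be the map in the opposite direction. We use the Fourier transform on each $X_\alpha^b$. For a parameter $\xi\in X_b$ we label the momentum $q\in X_\alpha^b$ by $p=\xi+q$. Define
\[
T^b_\Lambda(\xi,z)=L^b+\xi^2-z+Jm_\Lambda(p)J'\quad\text{on }L^2(X^b).
\]
The summand of $Jm_\Lambda J'$ with index $\alpha$ lies in $\cC_\alpha$. So the fibers of $T^b_\Lambda(\xi,z)_{[a]}$ are the operators $T^a_\Lambda(\xi+\xi',z)$ with $\xi'\in X_a^b$.

Let $|z|\le\kappa\Lambda^2$. If $|\xi|\ge\Lambda$, then the regulator vanishes and $|\arg(z-\xi^2)-\pi|<\varphi$. So $T^b_\Lambda(\xi,z)$ is invertible by Proposition \ref{physical} a). If $\tau\notin\cT^b$ and $\Lambda$ is small, then by Proposition \ref{physical} b) it is invertible for $|\xi|\le\Lambda$ as well. Indeed, either $I$ is empty and $L^b$ is invertible, or $I=\{b\}$. In the second case $L^b$ is invertible on $\ker P_b$, and
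\begin{equation}\label{minimal}
T^b_\Lambda(\xi,z)P_b=G_\Lambda(\xi,z)^{-1}P_b .
\end{equation}

\emph{Step 2: the effective interaction.} From now on let $\tau\in\cT^b$. Then $I$ is non-empty and $b\notin I$, as in section \ref{sec:flow}. Let $w>0$ be a continuous function on $X^b$ which decays faster than any power, and take $\fh_\sigma=L^2(X^b)$. Let $U\in\cC_b$, and suppose that $E=(T^b_\Lambda+U)^{-1}$ exists. With the momenta restricted to a ball containing $\{|p|\le\Lambda\}$, we associate to $T^b_\Lambda+U$ the operator
\begin{equation}\label{effective}
W=\begin{pmatrix}G_\Lambda^{-1}(J'EJ-G_\Lambda)G_\Lambda^{-1}&G_\Lambda^{-1}J'Ew\\[2pt] wEJG_\Lambda^{-1}&wEw\end{pmatrix}.
\end{equation}

For $\Lambda>0$ this is given by a smooth kernel, on any open set of parameters where $E$ exists. In fact $E=\sum_cE_c\in\cC$ by Lemma \ref{fredholm}, and $P_\alpha E_cP_\beta\in\cC_a$ with $a=\alpha\vee c\vee\beta$. The fibers of an operator in $\cC_a$ are smooth in the momentum along $X_a^b$, even after multiplication by $\langle x^a\rangle^n$ on both sides. Pairing them with plane waves gives a smooth function of level $a$. Since the elements of $\mathcal I$ are pairwise incomparable, we have $a>\alpha,\beta$ unless $c\le\alpha=\beta$. By \eqref{minimal} the exceptional terms add up to $G_\Lambda$, which has been subtracted. The other blocks are treated in the same way, since $w\in\cC_b$. Note that the components of $W^{II}$ of a level $a<b$ do not depend on $U$. They coincide with those associated to $T^a_\Lambda$.

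Next let $0\le\Lambda'\le\Lambda$, let $z$ be such that $G_{\Lambda'}$ is defined, and let $U_0$ be a bounded operator on $\fh_\sigma$. We claim:
\begin{equation}\label{change}
\begin{gathered}
T^b_{\Lambda'}+U-wU_0w\ \text{ is invertible if and only if }\ W\star\big((G_{\Lambda'}-G_\Lambda)\oplus U_0\big)\\
\text{is defined, and the latter is then the associated operator.}
\end{gathered}
\end{equation}
To check this put $\mathbf J=(J,w)$, $\mathbf J'=\binom{J'}{w}$, $\mathbf F=\mathbf J'E\mathbf J$ and $\mathbf D=(m_\Lambda-m_{\Lambda'})\oplus U_0$. The new operator is $E^{-1}-\mathbf{JDJ}'$. It is invertible if and only if $1-\mathbf{DF}$ is, and then $\mathbf F$ is replaced by $\mathbf F\star\mathbf D$. Let $\mathbf G=G_\Lambda\oplus1$ and $\mathbf G'=G_{\Lambda'}\oplus1$, and let $C=\mathbf G'\mathbf{DG}=(G_{\Lambda'}-G_\Lambda)\oplus U_0$. From $\mathbf F=(G_\Lambda\oplus0)+\mathbf GW\mathbf G$ we get
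\[
1-\mathbf{DF}=\mathbf G'^{-1}(1-CW)\mathbf G,\qquad\mathbf F\star\mathbf D=(G_{\Lambda'}\oplus0)+\mathbf G'(W\star C)\mathbf G',
\]
which proves \eqref{change}.

We now show by induction over $b$ that the following holds if $H^b$ is regular at $\tau$.
\begin{enumerate}
\item[$(\mathrm S_b)$] For all small $\Lambda$ the operator $T^b_\Lambda(\xi,z)$ is invertible for $\xi\in X_b$ and $|z|\le\kappa\Lambda^2$. Its kernel $W$ satisfies $\|D_\Lambda W^{II}\|_0\to0$ as $\Lambda\to0$.
\end{enumerate}
By $(\mathrm R_\tau)$ we may assume $(\mathrm S_a)$ for all $a<b$ with $\tau\in\cT^a$. The other $a<b$ were treated in Step 1. Regularity of $H^b$ itself is not used before Step 5.

\emph{Step 3: a counterterm.} Let $\varepsilon$ be as in Theorem \ref{flow}. Fix $\Lambda_0$ so small that all $T^a_{\Lambda_0}$ with $a<b$ are invertible, and that the rescaled components of the levels $a<b$ are smaller than $\varepsilon$. We claim that, if $\Lambda_0$ is small enough, there is an operator $U=\sum_iu_i\langle u_i',\cdot\rangle$ of finite rank with the following properties. The $u_i$ and $u_i'$ are rapidly decreasing. For $(\xi,z)$ near $(0,0)$ the operator $T^b_{\Lambda_0}+U$ is invertible, and the component of level $b$ of $D_{\Lambda_0}W^{II}$ is smaller than $\varepsilon$ too. By continuity it suffices to consider $\xi=0$, $z=0$.

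The operator $T^b_{\Lambda_0}(\xi,0)$ depends on $\xi$ only through $\xi^2$, and it makes sense for any value $\xi^2\ge0$, even if $X_b=\{0\}$. It is Fredholm for all these values by Lemma \ref{fredholm}, and it is invertible for $\xi^2\ge\Lambda_0^2$. So $T^b_{\Lambda_0}(0,0)$ has index zero. Adding an isomorphism from its kernel onto the kernel of its adjoint, we obtain an invertible operator $T_1$. Both kernels lie in $\cD$. It remains to cancel the component of level $b$ of $J'T_1^{-1}J$.

We have $J'J=1+K$, where $K$ is given by a smooth kernel which does not depend on $\Lambda_0$. Let $0\le\psi\le1$ be smooth, equal to $1$ for $|p|\le\Lambda_0$, and supported in $|p|\le2\Lambda_0$. By (A1) the norm of $K\psi$ on bounded functions on $\{|p|\le2\Lambda_0\}$ is $O(\Lambda_0^3)$, so we may assume that it is less than $1$. For smooth $f$ put $h_n=\psi\sum_{i\le n}(-K\psi)^if$. Then $Jh_n\in\cD$, and on $\{|p|\le\Lambda_0\}$
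\[
J'Jh_n=f-(-K\psi)^{n+1}f\to f\quad\text{uniformly}.
\]
Thus $J'\cD$ is uniformly dense among the continuous functions on this ball. By the same argument so is $J^*\cD$.

A continuous function of $(p,p')$ is a uniform limit of finite sums of products. So there is $F=\sum_if_i\langle f_i',\cdot\rangle$ with $f_i,f_i'\in\cD$ such that the component of level $b$ of $J'(T_1^{-1}-F)J$ is as small as we wish for $|p|,|p'|\le\Lambda_0$. After multiplying $F$ by a number close to $1$, we may assume that $1-T_1F$ is invertible. Then
\[
(T_1^{-1}-F)^{-1}=T_1+(1-T_1F)^{-1}T_1FT_1=:T^b_{\Lambda_0}(0,0)+U .
\]
Since $T_1$ and $T_1^*$ map $\cD$ to rapidly decreasing functions, $U$ has the required form.

\emph{Step 4: the flow.} Choose $w$ to decay so slowly that all $u_i/w$ and $u_i'/w$ are square integrable. Then $U=w\iota\iota'w$ with bounded maps $\iota:\C^n\to\fh_\sigma$ and $\iota':\fh_\sigma\to\C^n$. Let $W$ be associated to $T^b_{\Lambda_0}+U$. Multiply $D_{\Lambda_0}W$ by a cut-off function of $(\xi,z)$ which has small support and equals $1$ near $(0,0)$. Theorem \ref{flow} applies to the result. The flow acts separately for each value of the parameters, so the cut-off has no effect when $t$ is small.

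By \eqref{change} we conclude the following. For small $t$ and $\Lambda=t\Lambda_0$, the operator $T^b_\Lambda+U$ is invertible for $|\xi|\le\Lambda$ and $|z|\le\kappa\Lambda^2$, and its rescaled kernel is $W(t)$. Moreover, $L^b+U-z$ is invertible for small $z$ with $\varphi/2\le\arg z\le2\pi-\varphi/2$, and
\[
\Theta(z)=w(L^b+U-z)^{-1}w
\]
has an expansion of type $d$ with constant term $\Theta_0$.

\emph{Step 5: removal of the counterterm.} In the same region, $L^b-z$ is invertible if and only if the $n\times n$ matrix $Y(z)=(1-\iota'\Theta(z)\iota)^{-1}$ exists. In that case
\begin{equation}\label{krein}
\mathcal R(z):=w(L^b-z)^{-1}w=\Theta+\Theta\iota Y\iota'\Theta,\qquad Y=1+\iota'\mathcal R\iota .
\end{equation}

Suppose first that $\det(1-\iota'\Theta_0\iota)\ne0$. By Lemma \ref{ring}, $\mathcal R$ has an expansion of type $d$. Since $W^{\sigma\sigma}(t)\to\Theta_0$, statement \eqref{change} shows that $T^b_\Lambda$ is invertible for small $\Lambda$. The block $II$ of its rescaled kernel is
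\[
W^{II}(t)+W^{I\sigma}(t)\,\iota\big(1-\iota'W^{\sigma\sigma}(t)\iota\big)^{-1}\iota'\,W^{\sigma I}(t)=O(t).
\]
So $(\mathrm S_b)$ holds in this case.

Suppose now that $\det(1-\iota'\Theta_0\iota)=0$. Let $z\to0$ along a sequence corresponding to $\lambda=\tau+\rmi\eta$ with $\eta\downarrow0$. Then $Y(z)$ exists by Proposition \ref{physical}, and $\|Y(z)\|\to\infty$. By \eqref{krein}, $\|\mathcal R(z)\|\to\infty$ and the matrices $Y(z)/\|\mathcal R(z)\|$ are bounded. Along a subsequence, therefore,
\begin{equation}\label{limit}
\mathcal R(z)/\|\mathcal R(z)\|\to wZw\ne0
\end{equation}
in norm, where $Z:L^2_{\rm comp}\to L^2_{\rm loc}$ satisfies $L^bZ=0$ and $(L^b)^*Z^*=0$. Lemma \ref{ucp} gives $1_BZ1_B\ne0$. As the sequence was arbitrary, we obtain for small $\eta$
\begin{equation}\label{bound}
\|\mathcal R(z)\|\le C\|1_BR^b(\tau+\rmi\eta)1_B\|\le C/\eta .
\end{equation}
In particular $H^b$ is not regular at $\tau$. So regularity forces the first case, and the induction is complete.

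In the second case \eqref{bound} also gives $|\det Y(z)|\le C\eta^{-n}$. Hence the expansion of $\det(1-\iota'\Theta(z)\iota)$ is not zero. By Lemma \ref{ring} and Cramer's rule, $Y$ exists for all small $z$ in the sector and has a complete expansion. By \eqref{krein} the same holds for $\mathcal R$, and its terms of negative order have finite rank. By \eqref{bound} there are no terms of order less than $-2$.

The theorem follows on taking $b=\top$ and using Proposition \ref{physical} a), since $(-z)^{1/2}=(1+\theta)k$.
\end{proof}

\begin{corollary}\label{test}
Let $\tau$ be a threshold satisfying $(\mathrm R_\tau)$. Let $O$ be a non-empty bounded open set, and let $\{f_n\}$ be dense in the unit ball of $L^2(O)$. Suppose there is a sequence $\eta_i\downarrow0$ along which $\langle f_n,(H-\tau-\rmi\eta_i)^{-1}f_n\rangle$ is bounded for each $n$. Then $H$ is regular at $\tau$.
\end{corollary}
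\begin{proof}
Take any ball $B$ containing $O$. In the second case of Step 5, the limit \eqref{limit} would satisfy $\langle f_n,Zf_n\rangle=0$ for all $n$. Then $1_OZ1_O=0$ by polarization, contrary to Lemma \ref{ucp}. So the first case occurs for every such $B$.
\end{proof}

\section{Applications: coupling constants, time decay and divergence}\label{sec:appl}

\subsection{Almost all coupling constants}

Let $\cA_0\subset\cA\setminus\{0\}$ be a set such that every non-zero element of $\cA$ is a join of elements of $\cA_0$. For $N$ particles one may take the pairs. For $c\in\cA_0$ let $Q_c\ge0$ be a bounded potential satisfying (A2) which has a positive lower bound on some non-empty open set. For $g\in\R^{\cA_0}$ let $H_g$ be obtained from $H$ by replacing $V_c$ with $V_c+g_cQ_c$.

\begin{theorem}\label{generic}
For Lebesgue almost every $g$, each of the operators $H_g^b$, including $H_g$ itself, is regular at all its thresholds. For such $g$ the cut-off resolvent of $H_g$ has an expansion of type $d(\tau)$ at every threshold $\tau$.
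\end{theorem}
\begin{proof}
We use Kolmogorov's bound for fractional moments, as in \cite{AM}. Let $a<b$, and choose $c\in\cA_0$ with $c\le b$ and $c\not\le a$. Then $H^a_g$ does not depend on $g_c$. Let $O\subset X^b$ be a non-empty bounded open set on which $Q=Q_c(x^c)$ has a positive lower bound, and take $f_n$ as in Corollary \ref{test}. Put
\[
h_n(g,\lambda)=\langle f_n,(H^b_g-\lambda)^{-1}f_n\rangle,\qquad\Psi(g,\lambda)=\sum_n2^{-n}|h_n(g,\lambda)|^{1/2}.
\]

Fix $\lambda$ with $\Im\lambda>0$ and all coupling constants except $g_c$. For $\Im g_c\le0$ the function $h_n$ is bounded and holomorphic in $g_c$, and $\Im h_n\ge0$. Write $f_n=Q^{1/2}\tilde f_n$ with $\|\tilde f_n\|\le C$. At $g_c=-\rmi$ the vector $u=(H^b_g-\lambda)^{-1}f_n$ satisfies $\|Q^{1/2}u\|^2\le|\langle Q^{1/2}u,\tilde f_n\rangle|$, so that $|h_n|\le C^2$ there. The harmonic function $\Re(-\rmi h_n)^{1/2}$ is at least $|h_n/2|^{1/2}$. Poisson's formula therefore gives
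\[
\int_\R\Psi(g,\lambda)\,\frac{dg_c}{1+g_c^2}\le C',
\]
uniformly in $\lambda$.

Let $\mathcal N_{ab}$ be the set of those $g$ for which $\Psi(g,\tau+\rmi/l)\to\infty$ as $l\to\infty$ for some eigenvalue $\tau$ of $H^a_g$. It is the projection of a Borel set of pairs $(g,\tau)$, so it is Lebesgue measurable. The eigenvalues of $H^a_g$ are countable and independent of $g_c$. By Fatou's lemma, $\mathcal N_{ab}$ thus meets every line in the direction of $g_c$ in a null set. Hence it is a null set.

If $g$ lies in none of the $\mathcal N_{ab}$, then Corollary \ref{test} and induction over $b$ show that every $H_g^b$ is regular at all its thresholds. Now apply Theorem \ref{main}.
\end{proof}

\subsection{Eigenvalues and time decay}

Let $P_{\rm c}$ be the projection onto the continuous subspace of $H$.

\begin{theorem}\label{decay}
Assume $(\mathrm R_\tau)$ for all thresholds $\tau$.
\begin{enumerate}[a)]
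\item Every bounded interval contains only finitely many thresholds and eigenvalues of $H$, embedded ones included.
\item Suppose in addition that $H$ is regular at all its thresholds. Let $f\in C_c^\infty(\R)$, and let $\chi$ be bounded with compact support. Then in operator norm, as $t\to+\infty$,
\[
\chi e^{-\rmi tH}f(H)P_{\rm c}\chi\sim\sum_\tau e^{-\rmi t\tau}\Big(t^{-d(\tau)/2}E_\tau+\sum_{j>d(\tau)}t^{-j/2}E_{\tau,j}(\log t)\Big).
\]
Here $\tau$ runs over the thresholds in $\supp f$, the $E_\tau$ are bounded operators, and the $E_{\tau,j}$ are operator valued polynomials. In particular the left hand side is $O(t^{-3/2})$.
\end{enumerate}
\end{theorem}
\begin{proof}
a) By induction we may assume that $\cT^b$ is locally finite. By Proposition \ref{physical}, the function $1_BR^b(\lambda)1_B$ continues meromorphically across $\R\setminus\cT^b$, and its poles on this set are the eigenvalues. By Theorem \ref{main} they do not accumulate at $\cT^b$.

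b) We may take $\chi=1_B$. By Stone's formula the operator is the Fourier transform of $f(\lambda)\,\pi^{-1}\Im\big(\chi(H-\lambda-\rmi0)^{-1}\chi\big)$, with the pole terms omitted. This function is smooth away from the thresholds. The expansion at $\tau$ holds in a sector around each real direction, so by Cauchy's estimates it may be differentiated. Near $\tau$ the function is thus a finite sum of terms
\[
(\lambda-\tau\pm\rmi0)^{j/2}\log^l(\lambda-\tau\pm\rmi0)
\]
with operator coefficients, plus a remainder with as many derivatives as we wish. Up to $O(t^{-\infty})$, such a term contributes $e^{-\rmi t\tau}t^{-j/2-1}$ times a polynomial in $\log t$. This polynomial has degree at most $l$, and at most $l-1$ if $j$ is even. The claim follows because the expansion is of type $d(\tau)$.
\end{proof}

\begin{rem}
By Theorem \ref{generic}, both parts hold for almost all coupling constants. For smooth potentials satisfying {\rm(A2)} there are no positive eigenvalues \cite{FH}, so a) says that the set of all eigenvalues and thresholds is finite. If in addition $V_a\ge0$, then $0$ is the only threshold and Example \ref{repulsive} applies. For $N$ particles in $\R^\nu$ the rate in b) is then $O(t^{-\nu(N-1)/2})$.
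\end{rem}

\subsection{A divergent expansion}

Consider four particles in $\R^3$ whose only interaction is a potential $V$ depending on the relative positions of the first three. Then $X=\R^6\oplus\R^3$ and $H=h\otimes1+1\otimes p^2$ with $h=p^2+V$. Let $V\in C_c^\infty(\R^6)$ be radial, non-negative and not zero. By Example \ref{repulsive} and Theorem \ref{main},
\[
\chi(H+k^2)^{-1}\chi\sim\sum_{j,l}A_{j,l}\,k^j(\log k)^l .
\]

\begin{theorem}\label{diverge}
Let $\chi$ be the characteristic function of a ball about the origin. Then $\sum_{j,l}\|A_{j,l}\|\,k^j|\log k|^l=\infty$ for all $0<k<1/e$. Hence the cut-off resolvent of $H$ is not $z\log z$-Hahn holomorphic in the sense of \cite{MS}.
\end{theorem}
\begin{proof}
We first describe the resolvent of $h$ on radial functions, with radial variable $\rho$. Let $\phi$ be the solution of $(h+u)\phi=0$ which is regular at the origin and has $\phi(0)=1$. The solution which equals $u\rho^{-2}K_2(\sqrt u\rho)$ for large $\rho$ has the form $\psi_1+u^2\log u\,\psi_2$, where $\psi_1,\psi_2$ are solutions which are entire in $u$. For $u=0$ and large $\rho$ we have $\psi_1=2\rho^{-4}$, $\psi_2=-\frac1{16}$, and $\phi=c_1-c_2\rho^{-4}$ with $c_1,c_2>0$. So the Wronskians $w_i(u)$ of $\phi$ and $\psi_i$ do not vanish at $u=0$.

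The radial Green function is the product of $\phi$, at the smaller radius, and
\[
\frac{\psi_1+u^2\log u\,\psi_2}{w_1+u^2\log u\,w_2}=\frac{\psi_2}{w_2}+\frac{w_2\psi_1-w_1\psi_2}{w_2(w_1+u^2\log u\,w_2)}
\]
at the larger one. Here $w_2\psi_1-w_1\psi_2$ is a non-zero multiple of $\phi$. Let $f_1\ge0$ be a non-zero radial test function supported in a small annulus. Then
\[
F(u):=\langle f_1,(h+u)^{-1}f_1\rangle=F_0(u)+\frac{\beta(u)}{1+\gamma(u)u^2\log u},
\]
where $F_0,\beta,\gamma$ are holomorphic near $0$ and real on the real axis, and $\beta(0)\gamma(0)\ne0$.

Let $f_2\in C_c^\infty(\R^3)$ have small support and non-zero integral. Then
\[
\Phi(v):=\langle f_1\otimes f_2,(H+v)^{-1}f_1\otimes f_2\rangle=\int_0^\infty\varrho(\mu)\mu^{1/2}F(v+\mu)\,d\mu,
\]
where $\varrho$ is entire, real on the real axis, and $\varrho(0)>0$. For small $v>0$ the substitution $\mu=v(1-x)$ gives
\[
\Phi(ve^{\rmi\pi})-\Phi(ve^{-\rmi\pi})=-2\pi\rmi\,v^{3/2}Q(v,\log v),\qquad Q(v,\ell)=\int_0^1\frac{\omega\,q\;dx}{(q+\ell+\log x)^2+\pi^2},
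\]
with $q=(\gamma(-vx)v^2x^2)^{-1}$ and $\omega=\varrho(v-vx)(1-x)^{1/2}\beta(-vx)$. Near the origin $Q$ is a holomorphic function of the two variables $v$ and $v^2\ell$.

Write the part of the expansion of $\Phi$ with non-integer powers of $v$ as $2\pi v^{3/2}S(-v,\log v)$, where $S(v,\ell)=\sum_nv^nS_n(\ell)$ with polynomials $S_n$. Comparing the jumps gives the formal identity
\begin{equation}\label{difference}
S(v,\ell+\rmi\pi)+S(v,\ell-\rmi\pi)=Q(v,\ell).
\end{equation}
In particular $\deg S_n\le n/2$. Suppose that the series in the theorem converges for some $k$. Then the coefficients of $S_n$ are bounded by $C^{n+1}$. So for some $\delta>0$, the series $S$ defines a bounded holomorphic solution of \eqref{difference} for $|v|<\delta$ and $|\ell|<\delta|v|^{-2}$.

Two other solutions of \eqref{difference} are
\[
S_\pm(v,\ell)=\sum_{n\ge0}(-1)^nQ\big(v,\ell\pm\rmi\pi(2n+1)\big).
\]
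Consider the two sectors $-\pi/8\le\arg v\le5\pi/8$ and $-5\pi/8\le\arg v\le\pi/8$. For small $v$ in one of them, $q$ stays away from the direction $-\rmi$. After decreasing $\delta$ we have $|q+\ell+\log x+\rmi y|\ge c(|q|+y)$ there, for $y\ge0$ and $|\ell|<\delta|v|^{-2}$. Hence the series for $S_+$ converges absolutely to a bounded holomorphic function. The same holds for $S_-$ on the other sector.

The difference $S_\pm-S$ changes sign under $\ell\mapsto\ell+2\pi\rmi$. It therefore extends to a bounded function on the strip $|\Re\ell|<\frac12\delta|v|^{-2}$. Its Fourier expansion in the functions $e^{(n+1/2)\ell}$ shows that
\[
|S_\pm(v,0)-S(v,0)|\le Ce^{-\delta/(4|v|^2)}.
\]
This holds on a sector of opening $3\pi/4>\pi/2$. By the Phragm\'en--Lindel\"of principle the difference vanishes. Thus $S_+(v,0)=S_-(v,0)$ for small $v>0$.

On the other hand, the partial fraction expansion of $1/\sinh$ gives
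\[
S_+(v,0)-S_-(v,0)=\sum_{n\in\Z}(-1)^nQ\big(v,\rmi\pi(2n+1)\big)=\frac1{2\pi\rmi}\int_0^1\frac{\omega\,q\;dx}{\sinh\frac12(q+\log x)}.
\]
For small $v>0$ the integrand is real and has no zero in $(0,1)$. This is a contradiction.
\end{proof}

\end{document}
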